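\documentclass[a4paper]{amsart}
\usepackage[margin=3cm,top=2.5cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\CCC}{\mathscr C}
\newcommand{\MMM}{\mathscr M}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title[Vlasov-Poisson systems in a domain and in dimension four]{The Vlasov-Poisson(-Fokker-Planck) system\\ in a domain and in dimension four:\\ Gain of integrability, global solutions and scattering}
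\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study large solutions of the kinetic Fokker-Planck equation coupled with the Poisson equation, and of its collisionless version. We show that the force field remains under control as long as the distribution function and the kinetic energy are bounded, both in bounded domains of $\R^3$ with Maxwell reflection and in $\R^4$. As a consequence, the Vlasov-Poisson-Fokker-Planck system with specular reflection is globally well-posed in every bounded $C^{1,1}$ domain of $\R^3$, convex or not. Moreover, the repulsive Vlasov-Poisson system in $\R^4$ has a global classical solution for every nonnegative $C^1_c$ datum, and this solution scatters. In the attractive case the same holds below a sharp threshold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the Vlasov-Poisson-Fokker-Planck (VPFP) system
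\begin{gather}
\label{eq:V}
\partial_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=\sigma\,\CCC f,\qquad \CCC f:=\Delta_v f+\dv_v(vf),\\
\label{eq:P}
E=-\kappa\nabla_x\phi,\qquad -\Delta_x\phi=\rho:=\int_{\R^d}f\,dv,
\end{gather}
for a function $f=f_t(x,v)\ge0$ on $\UU:=(0,T)\times\OO$, $\OO:=\Omega\times\R^d$, with initial datum $f_0$. The interaction is repulsive if $\kappa=1$ and attractive if $\kappa=-1$. We take $\sigma\in[0,1]$, so that the Vlasov-Poisson (VP) system, $\sigma=0$, is included. We work in two settings.

\smallskip
{\bf (D)} {\it A domain in dimension $d=3$.} Here $\Omega\subset\R^3$ is bounded and of class $C^{1,1}$, and $\phi=0$ on $\partial\Omega$. We write $n_x$ for a Lipschitz extension to $\overline\Omega$ of the outward unit normal. We set $\Sigma:=\partial\Omega\times\R^3$, $\Gamma:=(0,T)\times\Sigma$ and $\Gamma_\pm:=\Gamma\cap\{\pm\, n_x\cdot v>0\}$. The trace $\gamma f$ obeys the Maxwell condition
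\begin{equation}\label{eq:BC}
\gamma f(t,x,v)=(1-\iota(x))\,\gamma f(t,x,\VV_xv)+\iota(x)\,\MMM(v)\,\widetilde{\gamma f}(t,x)\quad\text{on }\Gamma_-,
\end{equation}
where $\iota:\partial\Omega\to[0,1]$ is measurable and
$$
\VV_xv:=v-2(n_x\cdot v)n_x,\qquad \MMM(v):=\frac{e^{-|v|^2/2}}{2\pi},\qquad \widetilde{\gamma f}:=\int_{n_x\cdot v>0}\gamma f\;n_x\cdot v\,dv.
$$
Specular reflection is the case $\iota\equiv0$.

\smallskip
{\bf (W)} {\it The whole space in dimension $d=4$.} Here $\Omega=\R^4$ and $\phi=(4\pi^2|x|^2)^{-1}*\rho$. All boundary terms below are then zero.

\smallskip
Fix $m\ge10$, put $\jv:=(1+|v|^2)^{1/2}$ and $\omega:=\jv^m$, and let $X$ be the space defined by the norm
$$
\|h\|_X:=\|\omega h\|_{L^1(\OO)}+\|\omega h\|_{L^\infty(\OO)}.
$$
A {\it solution} on $[0,T]$ is a family $(f_t)_{0\le t\le T}$ of nonnegative functions, bounded in $X$, with a trace $\gamma f\ge0$ such that $\omega\gamma f\in L^\infty(\Gamma)$, \eqref{eq:BC} holds, and
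\begin{equation}\label{eq:Green}
\Big[\int_\OO f\psi\Big]_0^t+\int_0^t\!\!\int_\Sigma\gamma f\,\psi\;n_x\cdot v
=\int_0^t\!\!\int_\OO f\,\big(\partial_t\psi+v\cdot\nabla_x\psi+E\cdot\nabla_v\psi+\sigma\CCC^*\psi\big)
\end{equation}
for all $t\in[0,T]$ and $\psi\in C^\infty_c([0,T]\times\overline\OO)$, where $\CCC^*:=\Delta_v-v\cdot\nabla_v$. The density and the field of a solution are bounded functions.

\medskip
For $E=0$ and $\sigma=1$, Carrapatoso and Mischler \cite{CM} proved that solutions of \eqref{eq:V}, \eqref{eq:BC} gain integrability up to the boundary. We look for a gain of integrability which survives the coupling with a large self-consistent field. We have two goals:

\smallskip
(1) to solve the Cauchy problem for large data in a reflecting domain of arbitrary shape;

\smallskip
(2) to settle global regularity and long-time behavior for the repulsive VP system in dimension four. This is possible because the mechanism we find does not use the diffusion.

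\medskip
Both rest on the following a priori estimate.

\begin{theo}\label{th:apriori}
In setting {\rm(D)} or {\rm(W)}, let $f$ be a solution on $[0,T]$ and assume that
\begin{equation}\label{eq:K}
T+\|f\|_{L^\infty(\UU)}+\sup_{0\le t\le T}\int_\OO\jv^2f_t+\int_\OO\jv^9f_0\le K.
\end{equation}
Then
$$
\int_0^T\|E_t\|_{L^\infty(\Omega)}^d\,dt\le C,
$$
where $C$ depends only on $K$ and $\Omega$, and not on $\sigma$, $\kappa$ or $\iota$.
\end{theo}

In $\R^3$, such a control of the field is the heart of the global existence theorems of Pfaffelmoser \cite{Pf}, Schaeffer \cite{Sch} and Lions and Perthame \cite{LP} for VP, and of Bouchut \cite{Bou} for VPFP. Those proofs compare trajectories with straight lines, or use the explicit free propagator. Neither tool is available in a non-convex domain with reflecting walls.

We use instead the compensated integrability inequality of Serre \cite{Se1,Se2}. Serre applied it to the mass-momentum tensors of several models, including the Boltzmann and VP equations, and derived space-time estimates from the conservation laws. The new point here is to apply it to the tensors
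$$
\int_{\R^d}\jv^j\,(1,v)\otimes(1,v)\,f\,dv,\qquad j\ge0,
$$
and to iterate in $j$. The divergence of such a tensor involves the force only through an $L^1$ norm, and the wall only through a weighted pressure. The pressure is controlled by the multiplier $n_x\cdot v$, as in \cite{CM,Mi}. In return we learn that fast particles cannot stay concentrated in space, and this is enough to raise $j$ by $1/4$.

\medskip
Our second result concerns the Cauchy problem.

\begin{theo}\label{th:VPFP}
Consider either {\rm(D)} with $\iota\equiv0$ and $\kappa=\pm1$, or {\rm(W)} with $\kappa=1$. Let $0\le f_0\in X$. For every $\sigma\in(0,1]$ there is a unique global solution such that $\omega\nabla_vf\in L^2((0,T)\times\OO)$ for all $T>0$. It satisfies
\begin{equation}\label{eq:bound}
\sup_{0\le t\le T}\big(\|f_t\|_X+\|E_t\|_{L^\infty}\big)\le C(T,\Omega,m,\|f_0\|_X),\qquad\forall\,T>0,
\end{equation}
uniformly in $\sigma$. For $\sigma=0$ there is at least one global solution satisfying \eqref{eq:bound}.
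\end{theo}

Without boundary, global well-posedness of VPFP is due to Degond \cite{De} for $d\le2$ and to Bouchut \cite{Bou} for $d=3$. In three-dimensional domains with reflection, the large-data results we know of provide weak or renormalized solutions, without uniqueness or a bounded field; see Carrillo \cite{Ca} and Mischler \cite{Mi}. For VP with specular reflection, global classical solutions were constructed in bounded {\it convex} domains, under conditions on the datum near the grazing set \cite{HV,HJV,CI}.

\medskip
We finally turn to classical solutions of VP in $\R^4$. Let $C_*$ be the best constant in the inequality
\begin{equation}\label{eq:GN}
\|\nabla_x\phi_h\|_{L^2(\R^4)}^2\le C_*\,\|h\|_{L^1}^{1/2}\|h\|_{L^\infty}^{1/2}\int_{\R^8}|v|^2h,\qquad 0\le h\in C^1_c(\R^8),
\end{equation}
where $\phi_h$ is the potential generated by $h$.

\begin{theo}\label{th:VP4}
Consider {\rm(W)} with $\sigma=0$. Let $0\le f_0\in C^1_c(\R^8)$, and let $f$ be the maximal classical solution, defined on $[0,T_*)$.

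{\rm(i)} If $T_*<\infty$, then $\int|v|^2f_t$ is unbounded on $[0,T_*)$.

{\rm(ii)} Assume that $\kappa=1$, or that $\kappa=-1$ and $C_*\|f_0\|_{L^1}^{1/2}\|f_0\|_{L^\infty}^{1/2}<1$. Then $T_*=\infty$, and there exist $C>0$ and $0\le f_+\in C^1_c(\R^8)$ such that, for all $t\ge0$,
$$
\|\rho_t\|_{L^\infty}\le\frac C{(1+t)^4},\qquad \|E_t\|_{L^\infty}\le\frac C{(1+t)^3},\qquad
\sup_{x,v}|f_t(x+tv,v)-f_+(x,v)|\le\frac C{1+t}.
$$
The map $f_0\mapsto f_+$ is a bijection of this set of data onto itself.

{\rm(iii)} If $\kappa=-1$, then for every $a>1$ there is a datum with $C_*\|f_0\|_{L^1}^{1/2}\|f_0\|_{L^\infty}^{1/2}=a$ and $T_*<\infty$.
\end{theo}

Horst \cite{Ho1,Ho2} developed the local theory in every dimension and showed that attractive solutions can blow up when $d\ge4$. Part (iii) is his virial argument. To our knowledge, global regularity for the repulsive system in $\R^4$ has been open since that work, apart from small or symmetric data, and scattering was known only for such data or under an a priori decay assumption; see \cite{Sm,Pa}. The role of inequalities like \eqref{eq:GN} and of the pseudo-conformal symmetry in dimension four is studied by Lemou, M\'ehats and Rapha\"el \cite{LMR}. We obtain scattering from global regularity through that symmetry. The same transformation is used for small data in $\R^3$ in \cite{FOPW}.

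\begin{rem}
The scaling $f(\lambda^{d/2}t,\lambda^{d/2-1}x,v/\lambda)$ preserves VP and the $L^\infty$ norm, and multiplies the energy by $\lambda^{2+2d-d^2/2}$. Thus four is the last dimension in which these two quantities are subcritical.

Three questions are not settled here. When $\iota\not\equiv0$, the maximum principle does not bound $\|f\|_{L^\infty}$ independently of the field, so Theorem~\ref{th:apriori} remains conditional on that bound. We do not prove uniqueness in (D) when $\sigma=0$. Finally, the wall costs one velocity moment, and for this reason we do not treat bounded domains of $\R^4$.
\end{rem}

In Section~\ref{sec:mom} we bound velocity moments and boundary terms by weighted integrals of the force. Section~\ref{sec:gain} contains the gain of integrability and the iteration which prove Theorem~\ref{th:apriori}. Theorems~\ref{th:VPFP} and~\ref{th:VP4} are deduced in Sections~\ref{sec:WP} and~\ref{sec:VP4}, which can be read independently of each other.

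\section{Weighted moment estimates}\label{sec:mom}

We begin with three classical inequalities. In both settings,
\begin{gather}
\label{eq:HLS}
\|E\|_{L^q(\Omega)}\lesssim\|\rho\|_{L^p(\Omega)}\qquad\text{if }1<p<d,\quad\frac1q=\frac1p-\frac1d,\\
\label{eq:Einfty}
\|E\|_{L^\infty(\Omega)}\lesssim\|\rho\|_{L^1(\Omega)}+\|\rho\|_{L^p(\Omega)}\qquad\text{if }p>d.
\end{gather}
In (W) these follow from the Hardy-Littlewood-Sobolev and H\"older inequalities. In (D) they follow from the $W^{2,p}$ estimate for the Dirichlet problem \cite[Theorem~9.15 and Lemma~9.17]{GT} and the Sobolev embeddings. Next, splitting the velocity integral at $|v|=R$ and optimizing in $R$ gives
\begin{equation}\label{eq:rho}
\int_\Omega\rho^{1+2/d}\lesssim\|f\|_{L^\infty}^{2/d}\int_\OO|v|^2f.
\end{equation}

In the rest of this section and in Section~\ref{sec:gain}, $f$ is a solution satisfying \eqref{eq:K}. The constants implied by $\lesssim$ depend only on $K$, $\Omega$ and the exponents involved. In particular,
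\begin{equation}\label{eq:rho2}
\sup_{0\le t\le T}\big(\|\rho_t\|_{L^1}+\|\rho_t\|_{L^{1+2/d}}\big)\lesssim1.
\end{equation}
We introduce the interior quantities
$$
M_k:=\sup_{0\le t\le T}\int_\OO\jv^kf_t,\qquad N_j:=\int_\UU|E|\,\jv^jf,
$$
and the boundary quantities
$$
B_j:=\int_\Gamma\gamma f\,\jv^j(n_x\cdot v)^2,\qquad W_k:=\int_{\Gamma_+}\iota\,\gamma f\,\jv^k\,n_x\cdot v.
$$
We shall apply \eqref{eq:Green} to sums of products of a bounded Lipschitz function of $(t,x)$ and a smooth function of $v$ with polynomial growth. This is justified by mollifying the first factor, inserting cutoffs, and removing first the cutoff in $x$ and then the cutoff in $v$. Dominated convergence applies because the weights which occur have order at most $10$ in $\UU$ and at most $6$ on $\Gamma$.

\begin{lem}\label{lem:wall}
In setting {\rm(D)} we have $N_0+W_0\lesssim1$, and
$$
B_j\lesssim M_{j+2}+N_j,\qquad 0\le j\le3.
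$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
Take $\psi=(n_x\cdot v)\jv^j$ and $t=T$ in \eqref{eq:Green}. The boundary term is $B_j$, while
$$
|\psi|+|v\cdot\nabla_x\psi|+|\CCC^*\psi|\lesssim\jv^{j+2},\qquad|\nabla_v\psi|\lesssim\jv^j.
$$
This proves the bound on $B_j$. By \eqref{eq:HLS} and \eqref{eq:rho2},
$$
\int_\Omega|E|\rho\le\|E\|_{L^3}\|\rho\|_{L^{3/2}}\lesssim\|\rho\|_{L^{3/2}}^2\lesssim1.
$$
Hence $N_0\lesssim1$ and $B_0\lesssim1$. Since $\gamma f\ge\iota\MMM\widetilde{\gamma f}$ on $\Gamma_-$, we get $W_0=\int_0^T\!\int_{\partial\Omega}\iota\,\widetilde{\gamma f}\lesssim B_0\lesssim1$.
\end{proof}

For $\psi=\psi(v)$, condition \eqref{eq:BC} and the change of variables $v\mapsto\VV_xv$ give
\begin{equation}\label{eq:flux}
\int_{\R^3}\gamma f\,\psi\;n_x\cdot v\,dv=\int_{n_x\cdot v>0}\Big\{(1-\iota)\gamma f\,(\psi-\psi\circ\VV_x)+\iota\,\gamma f\,\psi-\iota\,\widetilde{\gamma f}\,\MMM\,\psi\circ\VV_x\Big\}\,n_x\cdot v\,dv.
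\end{equation}

\begin{lem}\label{lem:mom}
Let $1\le k\le5$ in setting {\rm(D)}, and $1\le k\le9$ in setting {\rm(W)}. Then
$$
M_k+W_k\lesssim1+N_{k-1}.
$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Take $\psi=\jv^k$ in \eqref{eq:Green}. We have $|\nabla_v\psi|\le k\jv^{k-1}$, and $\CCC^*\psi$ is bounded from above. In \eqref{eq:flux} the first term vanishes, and the integral of the third one is $O(W_0)$. Therefore
$$
\int_\OO\jv^kf_t+\int_0^t\!\!\int_{\Sigma}\iota\,\gamma f\,\jv^k(n_x\cdot v)_+\lesssim\int_\OO\jv^kf_0+TM_0+W_0+N_{k-1}
$$
for every $t\le T$. We conclude by \eqref{eq:K} and Lemma~\ref{lem:wall}.
\end{proof}

\section{Gain of integrability: Proof of Theorem~\ref{th:apriori}}\label{sec:gain}

\subsection{Two inequalities for determinants}

The first inequality is due to Serre \cite{Se1,Se2}, and we recall his proof. The divergence $\Div A$ of a matrix field is taken row by row, and $\|\cdot\|_{TV}$ is the total variation norm.

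\begin{lem}[Compensated integrability]\label{lem:Serre}
Let $n\ge2$, and let $A\in L^1(\R^n)$ take its values in the symmetric positive semidefinite $n\times n$ matrices. If $\Div A$ is a finite measure, then
$$
\int_{\R^n}(\det A)^{\frac1{n-1}}\le C_n\|\Div A\|_{TV}^{\frac n{n-1}}.
$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:Serre}]
By truncation, mollification and Fatou's lemma, we may assume that $A$ is smooth and compactly supported in an open ball $B$. Let $c_n$ be the volume of the unit ball, and let $g$ be smooth and positive on $\overline B$ with $\int_Bg=c_n$. The theorems of Brenier and Caffarelli on optimal transport give a convex function $u$, smooth in $B$, with $\det D^2u=g$ and $|\nabla u|\le1$. By the arithmetic-geometric mean inequality,
$$
n\int_B(g\det A)^{1/n}\le\int_B\operatorname{tr}(AD^2u)=-\int_B\Div A\cdot\nabla u\le\|\Div A\|_{TV}.
$$
Put $D:=(\det A)^{1/(n-1)}$. If $D\not\equiv0$, let $g$ tend uniformly to $c_nD/\int D$. The left-hand side tends to $nc_n^{1/n}(\int D)^{1-1/n}$.
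\end{proof}

The second inequality is where the bound on $\|f\|_{L^\infty}$ enters.

\begin{lem}\label{lem:det}
Let $0\le h\le K$ on $\R^d$, with $\jv^2h\in L^1$. Then
$$
\det\int_{\R^d}(1,v)\otimes(1,v)\,h\,dv\ge c_dK^{-2}\Big(\int_{\R^d}h\,dv\Big)^{d+3}
$$
for some constant $c_d>0$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
Assume that $r:=\int h>0$. Let $u$ and $\Theta$ be the mean and the covariance matrix of the probability density $h/r$. The matrix $\Theta$ is positive definite, and the determinant to be estimated equals $r^{d+1}\det\Theta$. The function $(v-u)\cdot\Theta^{-1}(v-u)$ has mean $d$. By Markov's inequality, the ellipsoid on which it is at most $2d$ carries at least half of the mass of $h$. This ellipsoid has volume $C_d\sqrt{\det\Theta}$, so $r/2\le KC_d\sqrt{\det\Theta}$.
\end{proof}

\subsection{A space-time estimate up to the boundary}

For $R\in\{1,2,4,\dots\}$ we set
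$$
\rho_R(t,x):=\int_{R\le\jv<2R}f\,dv,\qquad\text{so that}\qquad\rho=\sum_R\rho_R,\qquad\rho_R\lesssim R^d.
$$
We use the following exponents:
$$
\begin{array}{llll}
\text{in (D):}\quad& k_j:=j+2,& p_j:=2+\frac{4j}9,& j_*:=\frac52;\\[4pt]
\text{in (W):}\quad& k_j:=\max(2,j+1),\quad& p_j:=\frac74+\frac{5j}{16},\quad& j_*:=\frac{29}4.
\end{array}
$$
In both cases $p_j=1+\frac3d+\frac{(d+1)j}{d^2}$, and $j_*$ is the first multiple of $1/4$ such that $p_{j_*}>d$. The quantity we shall iterate on is
$$
Y_j:=1+N_j+M_{k_j}.
$$
It is finite for $0\le j\le j_*$, by the definition of a solution.

\begin{prop}\label{prop:ST}
For $0\le j\le j_*$ and every dyadic $R$,
$$
\int_0^T\!\!\int_\Omega\rho^{p_0}\lesssim Y_0^{1+1/d},\qquad\int_0^T\!\!\int_\Omega\rho_R^{p_0}\lesssim\big(R^{-j}Y_j\big)^{1+1/d}.
$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:ST}]
On $\R^{1+d}$ we define
$$
A(t,x):=\mathbf 1_{(0,T)\times\Omega}(t,x)\int_{\R^d}\jv^j\,(1,v)\otimes(1,v)\,f\,dv.
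$$
This matrix is symmetric and positive semidefinite. It is integrable because $j+2\le10$.

\smallskip\noindent{\sl Step 1. The divergence.}
Let $\psi(v)$ be one of the components of $\jv^j(1,v)$, and let $A_\psi$ be the corresponding row of $A$. For $\chi\in C^\infty_c(\R^{1+d})$, formula \eqref{eq:Green} applied to $\chi\psi$ reads
$$
\int_{\R^{1+d}}A_\psi\cdot\nabla_{t,x}\chi=\Big[\int_\OO f\chi\psi\Big]_0^T-\int_\UU f\chi\,(E\cdot\nabla_v\psi+\sigma\CCC^*\psi)+\int_\Gamma\gamma f\,\chi\psi\;n_x\cdot v.
$$
We have $|\psi|+|\CCC^*\psi|\lesssim\jv^{j+1}$ and $|\nabla_v\psi|\lesssim\jv^j$. The first two terms on the right are thus bounded by a constant times $(M_{j+1}+N_j)\|\chi\|_{L^\infty}$.

In (D) we also have $|\psi-\psi\circ\VV_x|\le2\jv^j|n_x\cdot v|$. Since $\chi$ does not depend on $v$, identity \eqref{eq:flux} bounds the last term by a constant times $(B_j+W_{j+1})\|\chi\|_{L^\infty}$. By Lemmas~\ref{lem:wall} and~\ref{lem:mom}, $B_j+W_{j+1}\lesssim1+N_j+M_{j+2}$. In both settings we have obtained
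$$
\|\Div A\|_{TV}\lesssim Y_j.
$$

\smallskip\noindent{\sl Step 2. The determinant.}
In the sense of symmetric matrices,
$$
A\ge R^j\int_{R\le\jv<2R}(1,v)\otimes(1,v)\,f\,dv\qquad\text{on }(0,T)\times\Omega.
$$
The determinant is monotone on positive semidefinite matrices. Lemma~\ref{lem:det} therefore gives
$$
(\det A)^{1/d}\gtrsim R^{j(1+1/d)}\rho_R^{1+3/d}.
$$
When $j=0$, the same lemma applied to $f$ itself gives $(\det A)^{1/d}\gtrsim\rho^{1+3/d}$. We conclude by Lemma~\ref{lem:Serre} with $n=d+1$.
\end{proof}

\subsection{The gain of moments}

We now use Proposition~\ref{prop:ST} twice: for the particles which create the field, and for those on which the field acts.

\begin{prop}\label{prop:gain}
Let $0\le j\le j_*$ and assume that $Y_j\lesssim1$.

{\rm(a)} If $p=p_0$ or $p_0<p<p_j$, then $\|\rho\|_{L^p((0,T)\times\Omega)}\lesssim1$.

{\rm(b)} If $p_j\le d$, then $N_\ell\lesssim1$ for all $0\le\ell<\ell_j$, where
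$$
\ell_j:=k_j-\frac{(d+3)k_j-(d+1)j}3\Big(\frac1{p_j}-\frac1d\Big).
$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
(a) The case $p=p_0$ follows from Proposition~\ref{prop:ST}, since $Y_0\le Y_j$. If $p_0<p<p_j$, the same proposition and the bound $\rho_R\lesssim R^d$ give
$$
\int_0^T\!\!\int_\Omega\rho_R^p\lesssim R^{d(p-p_0)-j(1+1/d)}=R^{d(p-p_j)}.
$$
We take $p$-th roots and sum over $R$.

\smallskip
(b) Take $p$ as in (a), so that $p<d$, and define
$$
\frac1q:=\frac1p-\frac1d,\qquad\theta:=\frac{d+3}{3q}.
$$
Then $1-\frac1q=(1-\theta)+\frac\theta{p_0}$. We claim that
\begin{equation}\label{eq:time}
0<\theta<1,\qquad\frac1p+\frac\theta{p_0}\le1.
\end{equation}
Both quantities decrease with $p$, so it suffices to consider $p=p_0$. For $d=3$ we find $q=6$, $\theta=\frac13$ and $\frac1p+\frac\theta{p_0}=\frac23$. For $d=4$ we find $q=\frac{28}9$, $\theta=\frac34$ and $\frac1p+\frac\theta{p_0}=1$. This proves \eqref{eq:time}.

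By (a) and \eqref{eq:HLS}, by the bound on $M_{k_j}$, and by Proposition~\ref{prop:ST}, respectively,
$$
\|E\|_{L^p_tL^q_x}\lesssim1,\qquad\|\rho_R\|_{L^\infty_tL^1_x}\lesssim R^{-k_j},\qquad\|\rho_R\|_{L^{p_0}_{t,x}}\lesssim R^{-j\frac{d+1}{d+3}}.
$$
We apply H\"older's inequality in $x$, and then in $t$ with the help of \eqref{eq:time}:
$$
\int_0^T\!\!\int_\Omega|E|\rho_R\le\int_0^T\|E\|_{L^q_x}\|\rho_R\|_{L^1_x}^{1-\theta}\|\rho_R\|_{L^{p_0}_x}^\theta\,dt\lesssim R^{-\lambda(p)},
$$
where
$$
\lambda(p):=(1-\theta)k_j+\theta j\,\frac{d+1}{d+3}=k_j-\frac{(d+3)k_j-(d+1)j}{3q}.
$$
Hence $N_\ell\lesssim\sum_RR^{\ell-\lambda(p)}\lesssim1$ whenever $\ell<\lambda(p)$. If $j=0$, then $\lambda(p_0)=\ell_0$. If $j>0$, then $\lambda(p)\to\ell_j$ as $p\uparrow p_j$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{th:apriori}]
We show by induction that $Y_j\lesssim1$ for $j=0,\frac14,\frac12,\dots,j_*$.

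\smallskip\noindent{\sl Step 1. The case $j=0$.}
Since $k_0=2$, only $N_0$ has to be bounded. In (D) this was done in Lemma~\ref{lem:wall}. In (W), \eqref{eq:HLS}, interpolation and \eqref{eq:rho2} give
$$
\int_{\R^4}|E|\rho\le\|E\|_{L^{8/3}}\|\rho\|_{L^{8/5}}\lesssim\|\rho\|_{L^{8/5}}^2\le\|\rho\|_{L^{3/2}}^{9/8}\|\rho\|_{L^{7/4}}^{7/8}\lesssim\|\rho\|_{L^{7/4}}^{7/8}.
$$
By the Cauchy-Schwarz inequality in time and Proposition~\ref{prop:ST},
$$
N_0\lesssim\Big(\int_0^T\!\!\int_{\R^4}\rho^{7/4}\Big)^{1/2}\lesssim(1+N_0)^{5/8}.
$$
As $N_0$ is finite, it follows that $N_0\lesssim1$.

\smallskip\noindent{\sl Step 2. The induction in setting {\rm(D)}.}
Assume that $Y_j\lesssim1$ for some $j\le\frac94$. Then $p_j\le3$, and
$$
\ell_j=j+2-\frac{(12+2j)(9-4j)}{9(18+4j)}\ge j+\frac43,
$$
because the numerator equals $108-30j-8j^2$ and the denominator is at least $162$. Proposition~\ref{prop:gain}(b) gives $N_{j+5/4}\lesssim1$. Lemma~\ref{lem:mom}, with $k=j+\frac94\le\frac92$, then gives $M_{j+9/4}\lesssim1$. Thus $Y_{j+1/4}\lesssim1$.

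\smallskip\noindent{\sl Step 3. The induction in setting {\rm(W)}.}
Assume that $Y_j\lesssim1$ for some $j\le7$. Then $p_j<4$, and we claim that $\ell_j>j+\frac14$. If $0\le j\le1$, then $k_j=2$ and
$$
\ell_j-j-\frac14=\frac74-j-\frac{(14-5j)(36-5j)}{12(28+5j)}=\frac{84+19j-85j^2}{12(28+5j)}>0.
$$
If $1\le j\le7$, then $k_j=j+1$ and
$$
\ell_j-j-\frac14=\frac34-\frac{(7+2j)(36-5j)}{12(28+5j)}=\frac{8j+10j^2}{12(28+5j)}>0.
$$
Proposition~\ref{prop:gain}(b) gives $N_{j+1/4}\lesssim1$. Lemma~\ref{lem:mom}, with $k=j+\frac54\le\frac{33}4$, then gives $M_{j+5/4}\lesssim1$. Together with \eqref{eq:K}, this yields $Y_{j+1/4}\lesssim1$.

\smallskip\noindent{\sl Step 4. The field.}
We have reached $Y_{j_*}\lesssim1$. Since $p_{j_*}>d$, Proposition~\ref{prop:gain}(a) bounds $\rho$ in $L^p((0,T)\times\Omega)$ for some $p>d$. By \eqref{eq:Einfty}, $\|E\|_{L^p_tL^\infty_x}\lesssim1$, and the theorem follows.
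\end{proof}

\section{Global well-posedness: Proof of Theorem~\ref{th:VPFP}}\label{sec:WP}

In this section $\iota\equiv0$, and $\sigma\in(0,1]$ until the last step. Apart from the use of Theorem~\ref{th:apriori}, the arguments are standard; see \cite{De,Ca,Mi}. We give them because we need to know how the bounds depend on the field.

\subsection{The linear problem}

Let $\HH:=L^2((0,T)\times\Omega;H^1(\R^d))$. We use the following form of the trace theorem of \cite{Mi}.

\begin{lem}\label{lem:trace}
Let $g\in\HH$ solve $\partial_tg+v\cdot\nabla_xg=\sigma\Delta_vg+G$ in the sense of distributions, with $G\in L^2_{\rm loc}([0,T]\times\overline\OO)$. Then $g\in C([0,T];L^2_{\rm loc}(\OO))$, and $g$ has a trace $\gamma g\in L^2_{\rm loc}(\Gamma_+\cup\Gamma_-)$ such that
\begin{multline}\label{eq:renorm}
\Big[\int_\OO\beta(g)\psi\Big]_0^t+\int_0^t\!\!\int_\Sigma\beta(\gamma g)\psi\;n_x\cdot v\\
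=\int_0^t\!\!\int_\OO\Big\{\beta(g)(\partial_t+v\cdot\nabla_x)\psi-\sigma\nabla_vg\cdot\nabla_v(\beta'(g)\psi)+G\beta'(g)\psi\Big\}
\end{multline}
for all $\beta\in C^2_b(\R)$ and all Lipschitz $\psi$ with compact support in $[0,T]\times\overline\OO$. One may also take $\beta(z)=z$ if $\psi|_\Gamma$ has compact support in $\Gamma_+\cup\Gamma_-$ and $\psi(0)$, $\psi(t)$ have compact support in $\OO$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
The statement is local in $(t,x)$. Average $g$ over translations in $(t,x)$ of size $\eps$, taken in a cone which points into $(0,T)\times\Omega$. The resulting function $g_\eps$ is smooth in $(t,x)$ up to the boundary. It solves the same equation with the mollified source $G_\eps$, and so satisfies \eqref{eq:renorm}. Locally, $g_\eps\to g$ in $\HH$ and $G_\eps\to G$ in $L^2$.

Now write the formula for $(g_\eps-g_{\eps'})^2$. Taking for $\psi$ the product of $n_x\cdot v$ and a cutoff shows that the boundary values form a Cauchy family in $L^2_{\rm loc}(\Gamma_+\cup\Gamma_-)$. Taking $\psi$ supported in $\OO$ and averaging over one endpoint of the time interval shows that $(g_\eps)$ is Cauchy in $C([0,T];L^2_{\rm loc}(\OO))$. We can then pass to the limit in each term.
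\end{proof}

Let $E\in L^\infty((0,T)\times\Omega)$ be given. For $0\le s\le m$, equation \eqref{eq:V} is equivalent to the following equation for $g=\jv^sf$, with $S=0$:
\begin{equation}\label{eq:g}
\partial_tg+v\cdot\nabla_xg=\sigma\Delta_vg+b\cdot\nabla_vg+cg+S.
\end{equation}
Here, with $w:=sv/\jv^2$,
$$
b:=\sigma(v-2w)-E,\qquad c:=E\cdot w+\sigma\big(d+|w|^2-\dv_vw-v\cdot w\big).
$$
Note that $|c|+|\dv_vb|\le C_m(1+|E|)$, and that $c=\sigma d$ when $s=0$.

\begin{lem}\label{lem:energy}
Let $g\in\HH$ solve \eqref{eq:g} with $S\in L^2(\UU)$, $g_0\in L^2(\OO)$ and $\gamma g=\gamma g\circ\VV_x$. Let $\beta\in C^2(\R)$ be convex, with $\beta(0)=\beta'(0)=0$ and $\beta''$ bounded. Then
$$
\Big[\int_\OO\beta(g)\Big]_0^t+\sigma\int_0^t\!\!\int_\OO\beta''(g)|\nabla_vg|^2=\int_0^t\!\!\int_\OO\big\{(cg+S)\beta'(g)-\beta(g)\dv_vb\big\}.
$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
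Let $\chi\in C^\infty_c([0,\infty))$ be nonincreasing and equal to $1$ near $0$. We use \eqref{eq:renorm} with $\beta_L(z):=\beta(z)\chi(|z|/L)$ and $\psi=\chi(|v|/L)$. In (W) we also insert a cutoff in $x$ and remove it at once. The boundary term vanishes, because $\beta_L(\gamma g)\psi$ is bounded and invariant under $\VV_x$, while $n_x\cdot v$ changes sign. We integrate by parts the term $b\cdot\nabla_v\beta_L(g)\,\psi$ and let $L\to\infty$. The functions $\beta_L''$ and $b\cdot\nabla_v\psi$ are bounded uniformly in $L\ge1$, so dominated convergence applies to the integrals over $\UU$. Monotone convergence applies at times $0$ and $t$.
\end{proof}

\begin{prop}\label{prop:lin}
Let $E\in L^\infty((0,T)\times\Omega)$ and $0\le f_0\in X$. The linear equation \eqref{eq:V} with specular reflection has a unique solution such that $\omega f\in\HH$. It satisfies
\begin{equation}\label{eq:lin}
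\|f_t\|_{L^\infty}\le e^{dt}\|f_0\|_{L^\infty},\qquad
\|f_t\|_X\le\|f_0\|_X\exp\Big(C_m\int_0^t(1+\|E_\tau\|_{L^\infty})\,d\tau\Big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
{\sl Step 1. Existence.}
Take $s=m$. Let $\Phi$ be the space of Lipschitz functions $\psi$ with compact support in $[0,T)\times\overline\OO$ such that $\psi=\psi\circ\VV_x$ on $\Gamma$. We equip it with the norm $(\|\psi\|_\HH^2+\|\psi(0)\|_{L^2}^2)^{1/2}$. For $h\in\HH$ and $\psi\in\Phi$, set
$$
\mathfrak a(h,\psi):=\int_\UU h\,\big(-\partial_t\psi-v\cdot\nabla_x\psi+\dv_v(b\psi)+(\lambda-c)\psi\big)+\sigma\nabla_vh\cdot\nabla_v\psi.
$$
This form is continuous in $h$. It is coercive on $\Phi$ for large $\lambda$, since
$$
\mathfrak a(\psi,\psi)=\frac12\|\psi(0)\|_{L^2}^2+\int_\UU\Big(\lambda-c+\frac12\dv_vb\Big)\psi^2+\sigma|\nabla_v\psi|^2.
$$
J.-L. Lions' version of the Lax-Milgram theorem \cite[Chapter~III]{Li} gives $h\in\HH$ such that $\mathfrak a(h,\psi)=\int_\OO\omega f_0\psi(0)$ for all $\psi\in\Phi$. Then $g:=e^{\lambda t}h$ solves \eqref{eq:g} with $S=0$.

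Comparing with \eqref{eq:renorm} for $\beta(z)=z$, we first find $g_0=\omega f_0$. Next, any Lipschitz function $\eta$ with compact support in $\Gamma_+$ extends by symmetry to $\Gamma$, and then to an element of $\Phi$ vanishing at $t=0$. The same comparison gives $\int_{\Gamma_+}(\gamma g-\gamma g\circ\VV_x)\,\eta\;n_x\cdot v=0$. Hence $\gamma g=\gamma g\circ\VV_x$. We put $f:=g/\omega$.

\smallskip\noindent{\sl Step 2. Estimates.}
Let $g=\jv^sf$ with $0\le s\le m$. Let $\beta$ be as in Lemma~\ref{lem:energy}, with $z\beta'(z)\le p\beta(z)$. Gr\"onwall's lemma gives
\begin{equation}\label{eq:beta}
\int_\OO\beta(g_t)\le\exp\Big(\int_0^t\big(p\|c\|_{L^\infty(\OO)}+\|\dv_vb\|_{L^\infty(\OO)}\big)\Big)\int_\OO\beta(g_0).
\end{equation}
For $p\ge2$ we may take $\beta(z)=|z|^p$ on $[-L,L]$, continued by its Taylor polynomials of order two. The case $p=2$, applied to a difference of solutions, gives uniqueness. The case $p=3$, with $\beta$ replaced by $\beta\mathbf 1_{z<0}$, gives $f\ge0$. Letting $L\to\infty$, taking $p$-th roots and letting $p\to\infty$, we get
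$$
\|g_t\|_{L^\infty}\le\|g_0\|_{L^\infty}\exp\int_0^t\|c\|_{L^\infty(\OO)}.
$$
The choice $\beta(z)=\sqrt{\eps^2+z^2}-\eps$, for which $p=2$, gives the $L^1$ bound as $\eps\to0$. With $s=0$ and $s=m$ we obtain \eqref{eq:lin}.

Finally, \eqref{eq:renorm} with $\beta$ vanishing exactly on $[0,\|g\|_{L^\infty}]$ shows that $\gamma g$ takes its values in this interval. Formula \eqref{eq:Green} then follows from \eqref{eq:renorm} with $s=0$ and $\beta$ equal to the identity on the range of $f$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{th:VPFP}]
{\sl Step 1. Local existence and uniqueness.}
Let $\mathcal B$ be the set of functions $h\ge0$ on $\UU$ such that $\|h_t\|_X\le2\|f_0\|_X$ for almost every $t$. It is complete for the distance $\|\jv^3(h^1-h^2)\|_{L^\infty_tL^2_{x,v}}$. By \eqref{eq:Einfty}, the field generated by $h\in\mathcal B$ is bounded by $C\|f_0\|_X$. Let $f=\Lambda h$ be the solution of the linear problem with this field. By \eqref{eq:lin}, $\Lambda$ maps $\mathcal B$ into itself if $T$ is small.

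Let $f^i=\Lambda h^i$, $i=1,2$, and let $E^i$ be the field of $h^i$. The function $g:=\jv^3(f^1-f^2)$ solves \eqref{eq:g} with $s=3$, $E=E^1$ and $S=-\jv^3(E^1-E^2)\cdot\nabla_vf^2$. Integrating by parts in $v$, we find
$$
\Big|\int_\OO Sg\Big|\le C\,\|E^1-E^2\|_{L^{2d/(d-2)}}\,\|\jv^3f^2\|_{L^d_xL^2_v}\,\big(\|g\|_{L^2}+\|\nabla_vg\|_{L^2}\big).
$$
By H\"older's inequality, $\|\jv^3f^2\|_{L^d_xL^2_v}\le C\|f^2\|_X$. By \eqref{eq:HLS} with $p=2$, and because $\jv^{-3}\in L^2(\R^d)$, the norm of $E^1-E^2$ is at most $C\|\jv^3(h^1-h^2)\|_{L^2}$. Lemma~\ref{lem:energy} with $\beta(z)=z^2$ and Young's inequality now give
$$
\|g_t\|_{L^2}^2\le C_\sigma\int_0^t\big(\|g_\tau\|_{L^2}^2+\|\jv^3(h^1_\tau-h^2_\tau)\|_{L^2}^2\big)\,d\tau.
$$
Thus $\Lambda$ is a contraction for some $T>0$ depending only on $\sigma$, $m$, $\Omega$ and an upper bound for $\|f_0\|_X$. The same inequality with $h^i=f^i$ gives uniqueness on any time interval. We obtain a maximal solution on some interval $[0,T_*)$, and $\|f_t\|_X$ is unbounded if $T_*<\infty$.

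\smallskip\noindent{\sl Step 2. The energy.}
Mass is conserved, and $\|f_t\|_{L^\infty}\le e^{dt}\|f_0\|_{L^\infty}$. The current $J:=\int vf\,dv$ belongs to $L^\infty_tL^2_x$, and $\partial_t\rho=-\dv_xJ$. Hence $t\mapsto\nabla\phi_t$ is locally Lipschitz with values in $L^2(\Omega)$, and $\frac d{dt}\|\nabla\phi\|_{L^2}^2=2\int_\Omega J\cdot\nabla\phi$. Combining this with \eqref{eq:Green} for $\psi=|v|^2$, we get
$$
\frac d{dt}\Big(\int_\OO|v|^2f+\kappa\|\nabla\phi\|_{L^2}^2\Big)=2\sigma\int_\OO(d-|v|^2)f\le2d\int_\OO f_0.
$$
If $\kappa=1$, this bounds the kinetic energy on bounded time intervals. If $\kappa=-1$ and $d=3$, the same conclusion holds because, by the Sobolev inequality and \eqref{eq:rho},
$$
\|\nabla\phi\|_{L^2}^2\le C\|\rho\|_{L^{6/5}}^2\le C\|\rho\|_{L^1}^{7/6}\|\rho\|_{L^{5/3}}^{5/6}\le C\|f\|_{L^1}^{7/6}\|f\|_{L^\infty}^{1/3}\Big(\int_\OO|v|^2f\Big)^{1/2}.
$$

\smallskip\noindent{\sl Step 3. Global existence.}
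Fix $T_1<\infty$. By Step~2, \eqref{eq:K} holds for all $T<\min(T_1,T_*)$, with a constant $K$ depending only on $T_1$, $\Omega$ and $\|f_0\|_X$. Theorem~\ref{th:apriori} bounds $\int_0^T\|E_t\|_{L^\infty}dt$, and then \eqref{eq:lin} bounds $\|f_t\|_X$, uniformly in $T$ and $\sigma$. Therefore $T_*=\infty$, and \eqref{eq:bound} follows from \eqref{eq:Einfty}.

\smallskip\noindent{\sl Step 4. The case $\sigma=0$.}
Let $f^\sigma$ be the solutions just constructed. By \eqref{eq:bound} and \eqref{eq:Green}, the functions $t\mapsto\int_\OO f^\sigma_t\psi$ are locally Lipschitz, uniformly in $\sigma$, for each $\psi\in C^\infty_c(\OO)$. Along a sequence $\sigma\to0$, the functions $\omega f^\sigma_t$ thus converge weakly-$*$ in $L^\infty(\OO)$ for every $t$. We may also assume that $\omega\gamma f^\sigma$ converges weakly-$*$ in $L^\infty$ on bounded time intervals. For each $t$, the densities converge weakly in every $L^p$ with $1<p<\infty$. By elliptic regularity the fields converge locally uniformly in $x$, and they are uniformly bounded. We can therefore pass to the limit in \eqref{eq:BC}, \eqref{eq:Green} and \eqref{eq:bound}.
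\end{proof}

\section{Regularity and asymptotic behavior in $\R^4$: Proof of Theorem~\ref{th:VP4}}\label{sec:VP4}

We use the classical local theory of Horst \cite{Ho1}, which holds in every dimension; see also the exposition for $d=3$ in \cite{Re}. For $0\le f_0\in C^1_c(\R^8)$ there is a unique maximal solution $f\in C^1([0,T_*)\times\R^8)$ whose support in $(x,v)$ is bounded on compact time intervals. It is constant along the characteristics $\dot x=v$, $\dot v=E(t,x)$. It conserves all Lebesgue norms and the energy
$$
\mathcal E:=\int_{\R^8}|v|^2f+\kappa\|\nabla\phi\|_{L^2}^2.
$$
If $T_*<\infty$, its velocity support is unbounded on $[0,T_*)$. Since $f(-t,x,-v)$ also solves the system, the same statements hold backward in time.

The constant $C_*$ in \eqref{eq:GN} is finite, by \eqref{eq:rho} and the estimate
$$
\|\nabla\phi\|_{L^2}^2\le C\|\rho\|_{L^{4/3}}^2\le C\|\rho\|_{L^1}^{1/2}\|\rho\|_{L^{3/2}}^{3/2}.
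$$

\begin{proof}[Proof of Theorem~\ref{th:VP4}]
{\sl Step 1. Global existence.}
Assume that $T_*<\infty$ and that the kinetic energy is bounded on $[0,T_*)$. For each $T<T_*$, $f$ is a solution on $[0,T]$ in the sense of the introduction, and \eqref{eq:K} holds with $K$ independent of $T$. By Theorem~\ref{th:apriori},
$$
\int_0^{T_*}\|E_t\|_{L^\infty}\,dt<\infty.
$$
This integral bounds the change of velocity along every characteristic. The velocity support is thus bounded, which is a contradiction. This proves (i).

Under the assumptions of (ii), we have $\int|v|^2f_t\le\mathcal E$ if $\kappa=1$, and
$$
\big(1-C_*\|f_0\|_{L^1}^{1/2}\|f_0\|_{L^\infty}^{1/2}\big)\int_{\R^8}|v|^2f_t\le\mathcal E
$$
if $\kappa=-1$. By (i), the solution is global, in both time directions.

\smallskip\noindent{\sl Step 2. Scattering.}
The function $g_0(y,w):=f_0(y,w+y)$ belongs to $C^1_c(\R^8)$ and has the same Lebesgue norms as $f_0$. By Step~1 it generates a global classical solution $g(s,y,w)$. We shall only use $g$ on the compact interval $0\le s\le1$. For $t\ge0$ put
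$$
\tau:=1+t,\qquad s:=\frac t\tau,\qquad y:=\frac x\tau,\qquad w:=\tau v-x,\qquad F(t,x,v):=g(s,y,w).
$$
The force kernel in $\R^4$ is homogeneous of degree $-3$, so
\begin{equation}\label{eq:conf}
\rho_F(t,x)=\tau^{-4}\rho_g(s,y),\qquad E_F(t,x)=\tau^{-3}E_g(s,y).
\end{equation}
The operator $\partial_t+v\cdot\nabla_x$ maps $s$, $y$ and $w$ to $\tau^{-2}$, $\tau^{-2}w$ and $0$. Moreover $\nabla_vF=\tau\nabla_wg$. Hence
$$
\partial_tF+v\cdot\nabla_xF+E_F\cdot\nabla_vF=\tau^{-2}\big(\partial_sg+w\cdot\nabla_yg+E_g\cdot\nabla_wg\big)=0.
$$
Since $F(0)=f_0$, uniqueness gives $F=f$. The functions $\rho_g$ and $E_g$ are bounded for $0\le s\le1$, so \eqref{eq:conf} gives the decay of $\rho$ and $E$.

Next, we have
$$
f_t(x+tv,v)=g\Big(1-\frac1\tau,\;v-\frac{v-x}\tau,\;v-x\Big).
$$
Define $f_+(x,v):=g(1,v,v-x)$, which belongs to $C^1_c(\R^8)$. Let $P$ bound $|w|$ on the support of $g$ for $0\le s\le1$. Both $f_t(x+tv,v)$ and $f_+(x,v)$ vanish if $|v-x|>P$. Otherwise they differ by at most $(1+P)\tau^{-1}\|g\|_{C^1([0,1]\times\R^8)}$. This is the third estimate in (ii).

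The maps $f_0\mapsto g_0$ and $g(1)\mapsto f_+$ are given by volume-preserving linear changes of variables. The map $g_0\mapsto g(1)$ is inverted by solving the system backward in time. Each of the three is a bijection of the set of data considered in (ii), and so is their composition.

\smallskip\noindent{\sl Step 3. Sharpness of the threshold.}
Let $\kappa=-1$ and $a>1$. By the definition of $C_*$, there is $0\le f_0\in C^1_c(\R^8)$ such that
$$
\|\nabla\phi_{f_0}\|_{L^2}^2>\frac{C_*}a\,\|f_0\|_{L^1}^{1/2}\|f_0\|_{L^\infty}^{1/2}\int_{\R^8}|v|^2f_0.
$$
This inequality is unchanged when $f_0$ is multiplied by a positive constant. We may thus assume that $C_*\|f_0\|_{L^1}^{1/2}\|f_0\|_{L^\infty}^{1/2}=a$, and then $\mathcal E<0$. In $\R^4$ we have $\int\rho\;x\cdot\nabla\phi=-\|\nabla\phi\|_{L^2}^2$, so that
$$
\frac{d^2}{dt^2}\int_{\R^8}|x|^2f=2\int_{\R^8}|v|^2f+2\int_{\R^4}\rho\;x\cdot E=2\mathcal E<0.
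$$
Since $\int|x|^2f$ is nonnegative, $T_*$ is finite. This proves (iii).
\end{proof}

\end{document}
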